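# On partially hyperbolic diffeomorphisms of the three-torus with positive center-unstable exponents and no physical measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite $r$ we construct a $C^r$ diffeomorphism of $\mathbb T^3$ with a partially hyperbolic splitting $E^s\oplus E^{cu}$, $\dim E^{cu}=2$, which has no physical measure and no SRB measure, although both Lyapunov exponents along $E^{cu}$ exist and are positive almost everywhere. This disproves a recent conjecture on the three-dimensional case of Viana's problem.

## 1. Introduction

Let $f$ be a diffeomorphism of a closed manifold $M$ with a *partially hyperbolic splitting* $TM=E^s\oplus E^{cu}$. This means that the splitting is continuous and $Df$-invariant, and that for some $C>0$ and $\theta<1$,
$$\|Df^t|E^s_x\|\le C\theta^t\min\{1,\|Df^t|E^{cu}_x\|_{\rm co}\}\qquad(x\in M,\ t\ge1).$$
Here $\|L\|_{\rm co}=\|L^{-1}\|^{-1}$.

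### 1.1. Motivation

Viana [14] conjectured that nonzero Lyapunov exponents almost everywhere force the existence of an SRB measure. For partially hyperbolic $C^2$ diffeomorphisms, Alves, Bonatti and Viana [1] obtained such measures from *nonuniform expansion* along $E^{cu}$. Alves, Dias, Luzzatto and Pinheiro [2] showed that it suffices to have
$$\limsup_{t\to\infty}\frac1t\sum_{i<t}\log\|Df|E^{cu}_{f^i(x)}\|_{\rm co}>0\tag{1.1}$$
on a set of positive volume. Whether positive exponents can replace nonuniform expansion is a question going back to [1]. If $\dim E^{cu}=1$, the two conditions coincide. Burguet [5] proved Viana's conjecture for $C^\infty$ surface diffeomorphisms, and Ben Ovadia and Burguet [3] proved a version in all dimensions under a stronger notion of nonzero exponents.

The recent preprint [11] disproves Viana's conjecture, even for partially hyperbolic systems. It predicts that the phenomenon disappears when $\dim E^{cu}=2$, and poses the following problem.

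**Conjecture** ([11]). *Let $f$ be a $C^2$ diffeomorphism of a compact three-manifold with a partially hyperbolic splitting $E^s\oplus E^{cu}$, $\dim E^{cu}=2$. If the Lyapunov exponents along $E^{cu}$ are positive at Lebesgue almost every point, then $f$ has a physical/SRB measure.*

We show that this conjecture is false.

### 1.2. Basic concepts

A point $x$ is *historic* if the measures $\frac1t\sum_{i<t}\delta_{f^i(x)}$ do not converge. A measure is *physical* if it is their limit for a set of points $x$ of positive volume. An invariant probability is *SRB* if it has a positive exponent almost everywhere and its conditional measures on Pesin unstable manifolds are absolutely continuous. We do not require SRB measures to be hyperbolic.

Positivity of exponents can be defined with lower or upper limits, and for individual vectors or for the co-norm. Statement (1) below implies all these versions.

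### 1.3. Main results and outline

**Theorem 1.** *For every integer $r\ge2$ there are numbers $\chi_1>\chi_2>0$ and a $C^r$ diffeomorphism $f$ of $\mathbb T^3$, with a partially hyperbolic splitting $E^s\oplus E^{cu}$, $\dim E^{cu}=2$, such that the following hold.*

1. *For Lebesgue almost every $x$,*
$$\lim_{t\to\infty}\tfrac1t\log\|Df^t|E^{cu}_x\|=\chi_1,\qquad\lim_{t\to\infty}\tfrac1t\log\|Df^t|E^{cu}_x\|_{\rm co}=\chi_2 .$$
2. *Lebesgue almost every point is historic. In particular, $f$ has no physical measure.*
3. *$f$ has no SRB measure.*

Both $\dim E^{cu}=2$ and $\dim M=3$ are minimal, by [2]. Passing to an iterate does not restore nonuniform expansion.

**Theorem 2.** *For the same $f$, every $n\ge1$ and Lebesgue almost every $x$, in the flat metric,*
$$\limsup_{t\to\infty}\frac1t\sum_{i<t}\log\|Df^n|E^{cu}_{f^{ni}(x)}\|_{\rm co}<0 .$$

Our construction needs $r<\infty$. We do not settle the $C^\infty$ version of the conjecture.

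In Section 2 we deform a linear Anosov map so that it has two saddles joined by a degenerate tangency. Near the tangency, a staircase function cuts a thin strip into $2^j$ pieces. The pieces shadow different orbits of the linear map, and all of them land in the next strip. Section 3 shows that orbits following this chain of strips have positive exponents and are historic.

The main difficulty is to prove that almost every orbit ends up in the chain. In Section 4 we sift each orbit for a time at which a neighborhood of the point in a curve contains a definite proportion of such orbits. The theorems are proved in Section 5, and the staircase is built in the Appendix.

Several ingredients have precedents. The saddles are made as in Mañé [10], and the tangency is related to the cubic one of Enrich [7]. Steering orbits by infinitely many small perturbations near a tangency goes back to Colli and Vargas [6] and Kiriki and Soma [8]. Burguet [4] used finite smoothness to obtain a positive exponent without the corresponding statistics. The staircase is in the spirit of Whitney [15]. Our arcs are a variant of the bounded curves of [5], and the selection of good times follows an idea of Pliss [12] and Liao [9].

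## 2. Construction of the diffeomorphism

We may assume $r\ge3$.

### 2.1. The linear map and the constants

The symmetric matrix
$$A_0=\begin{pmatrix}2&-1&0\\-1&2&-1\\0&-1&1\end{pmatrix}$$
has irreducible characteristic polynomial $x^3-5x^2+6x-1$. In orthonormal coordinates $(u,v,z)$, a power $A=A_0^N$ reads
$$A(u,v,z)=(\lambda^bu,\ \lambda v,\ \lambda^{-1-b}z),$$
where $b\in(0,1)$ does not depend on $N$. The planes $z=\text{const}$ are called *leaves* and the $v$-direction is called *vertical*. The *slope* of a vector tangent to a leaf is $\dot u/\dot v$.

Fix $a\in(\frac1{1+b},1)$, put $\eta=(1-a)/4$, and fix $\epsilon>0$ with
$$(1+a)(\tfrac12+2\epsilon)\le1-\eta,\qquad(\tfrac12-\epsilon)(1+a^{-1})>1.\tag{2.1}$$

Take four distinct periodic points $p_1,\dots,p_4$ of $A_0$, and let $Q_i(s)$ be the coordinate cube of radius $s$ about $p_i$. Fix $\rho>0$ such that the cubes $Q_i(1000\rho)$ are embedded and disjoint. Vertical lines are dense, so there is $\ell>\rho$ with the following properties.

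* **(D1)** A vertical segment of length $\ell$ meets every $(u,z)$-square of radius $\rho/10$.
* **(D2)** A $(u,v)$-square of side $\ell$ meets every $z$-segment of radius $\rho/10$.
* **(D3)** A vertical segment of length $\ell$ contains two segments of length $\rho$, at least $\rho$ apart, that miss $Q_1(10\rho)\cup Q_2(10\rho)$.

Choose $N$ so that $A$ fixes the $p_i$ and $\lambda^b,\lambda^{1-b},\lambda^a,\lambda^{1-a}$ are much larger than $\ell/\rho$. Write $\lg=\log_\lambda$, and define $m,g,\sigma>0$ by
$$m=\lg2=g+2\sigma,\qquad\sigma=(1-a)g/1000 .$$
Fix an integer $\nu>(2r+1)/b$ and then a large integer $K$. Put
$$n_j=3\nu j+2,\quad L_j=\lceil(aK+g)j\rceil,\quad l_j=L_j-n_j,\quad a_2=\frac{K+3b\nu-\sigma}{aK+g-3\nu}.$$
As $K\to\infty$ we have $a_2\to1/a$. So we may assume that $1<a_2<1+b$, that $(\frac12-\epsilon)(1+a_2)>1$, and that $l_j\ge(1-\epsilon/2)L_j$. We also take $K$ large enough for the finitely many later comparisons between a multiple of $K$ and a quantity independent of $K$. Set
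$$\kappa=\kappa_1=\lambda^{-a},\quad\kappa_2=\lambda^{-a_2},\quad\tau_j=\lambda^{-(1+a)Kj},\quad e_j=\kappa_2^{l_j}\lambda^{bn_j}\asymp\lambda^{(\sigma-K)j}.$$

Four parameters are chosen last, in this order: small numbers $\rho_0\gg h_0\gg\delta$, and a large integer $j_0$. The letter $C$, and the constants in $O(\cdot)$ and $\asymp$, do not depend on these four.

By (D1) there is $q=p_1+(0,v_q,0)$, with $\rho/2\le v_q\le3\rho/4$, such that
$$Aq=p_2+(U_q,0,Z_q),\qquad|U_q|,|Z_q|\le\rho/10 .$$

For $j\ge j_0$, the *window* of level $j$ is $I_j=[\frac1{j+1},\frac1j]$, with midpoint $w_j^*$. Cut it into $2^j$ equal *cells* $I_{j,i}$, numbered from left to right, with midpoints $w_{j,i}$. The *step* of a cell is obtained by deleting a fraction $j^{-2}$ of the cell at each end. Finally put
$$u_j^*=\kappa^{\lceil(1-a)Kj/a\rceil}(1+\tfrac1j),\qquad v_j^*=\lambda^{-Kj}(v_q+w_j^*),\qquad y_j=\kappa^{Kj}u_j^*\asymp\lambda^{-Kj}.$$

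### 2.2. Two saddles

The modifications in Sections 2.2 and 2.3 change only the first component of $A$. They are compactly supported and keep that component strictly increasing in $u$, so they produce diffeomorphisms.

Let $\beta$ be an even bump function, nonincreasing on $[0,\infty)$, equal to $1$ on $[-2\rho,2\rho]$ and supported in $[-3\rho,3\rho]$. In $Q_i(3\rho)$, $i=1,2$, replace the first component by
$$\lambda^bu-(\lambda^b-\kappa_i)\,u\,\beta(u)\beta(v)\beta(z).$$
This equals $\kappa_iu$ on $Q_i(2\rho)$. Its $u$-derivative is at least $\kappa_i$. Its $u$- and $v$-derivatives are bounded by an absolute multiple of $\lambda^b$, hence by $\lambda/10$.

Next we tilt the unstable direction of $p_1$. Let $\Gamma$ be smooth, with $|\Gamma'|\le1$, $\Gamma(v)=-v$ near $0$, and very small support. In $Q:=Q_1(\rho)$, add to the first component the term
$$\beta(4u)\beta(4z)\big(\Gamma(\lambda v)-\kappa\Gamma(v)\big).$$
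We take the support of $\Gamma$ inside $|v|<\rho\lambda^{-3}$, and so small that the $u$-derivative of this term is at most $\kappa/2$ in absolute value. Where $|u|,|z|\le\rho/2$, the coordinate $\tilde u=u-\Gamma(v)$ is multiplied by $\kappa$ at each iterate.

Let $P\subset Q$ be the image of $Q\cap\{|v|\le\rho/\lambda\}$. A point $x=p_1+(u,v,z)$ of $Q\setminus P$ is an *entry point*. Its *depth* is the largest $k\le\infty$ with $\lambda^k|v|\le\rho$, and its $k$-th iterate is its *exit point*. Iterating backwards shows that every point near $q$ is an exit point, and that the corresponding depth tends to infinity as the point tends to $q$.

If an entry point with $|u|,|z|\le\rho/2$ has exit point $q+(u',w',z')$ near $q$, then
$$v_q+w'=\lambda^kv,\qquad u'=\kappa^ku+\lambda^{-(1+a)k}(v_q+w').\tag{2.2}$$

### 2.3. Shadowing orbits and steering

Put $\iota(j)=3$ if $n!\le j<(n+1)!$ with $n$ even, and $\iota(j)=4$ otherwise.

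**Lemma 2.1.** *For each $j\ge j_0-1$ there are numbers $V_{j,1}<\dots<V_{j,2^j}$ in $(\rho/2,0.9\rho)$ and numbers $|\xi_{j,i}|\le\lambda^{-b\nu j}$ with the following properties.*

* *The intervals of radius $\rho\lambda^{-2j-3}$ about the $V_{j,i}$ are disjoint, over all $j$ and $i$.*
* *The $A$-orbit of $p_2+(\xi_{j,i},\lambda V_{j,i},0)$ misses $Q_1(5\rho)\cup Q_2(5\rho)$ at times $0,\dots,n_j-1$.*
* *This orbit lies in $Q_{\iota(j)}(\rho)$ at times $\nu j+1,\dots,n_j-1$.*
* *At time $n_j$ it equals $p_1+(u^*_{j+1},v^*_{j+1},z)$, with $|z|\le\rho/4$.*

*Proof.* Apply (D3) repeatedly to the images of the vertical segment $p_2+\{0\}\times[0.6\rho,0.8\rho]\times\{0\}$. Every infinite binary sequence $\omega$ then gives a number $V_\omega$ such that all positive iterates of $x_\omega=p_2+(0,V_\omega,0)$ miss $Q_1(10\rho)\cup Q_2(10\rho)$. If $\omega$ and $\omega'$ first differ at place $t$, then $|V_\omega-V_{\omega'}|\ge\rho\lambda^{-t}$. For level $j$, use the sequences $0^j1\theta000\dots$ with $\theta\in\{0,1\}^j$.

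By (D2), the $(u,v)$-square of radius $\rho/10$ about $p_{\iota(j)}$ contains a point $x''$ such that $Ax''$ lies on the $z$-segment of radius $\rho/10$ about $p_1+(u^*_{j+1},v^*_{j+1},0)$. Likewise, the square about $A^{\nu j+1}x_\omega$ contains a point $x'$ such that $Ax'$ lies on the $z$-segment about $A^{-2\nu j}x''$.

The orbit of $A^{-\nu j}x'$ has the required itinerary. Its initial point differs from $Ax_\omega$ by at most $\rho\lambda^{-b\nu j}$ in $u$, by at most $\rho\lambda^{-\nu j}$ in $v$, and not at all in $z$. So the separation of the $V_\omega$ is preserved. ∎

Let $\Xi(v)$ be a sum of rescaled bumps, one in each interval of Lemma 2.1. On the middle half of the interval about $V_{j,i}$ we prescribe the constant value
$$\Xi=\xi_{j,i}-\kappa_2^{l_j}(U_q-w_{j,i})\quad(j\ge j_0),\qquad\Xi=\xi_{j,i}\quad(j=j_0-1).$$
The bumps of level $j$ have $C^r$ norm $O\big((\lambda^{-b\nu j}+\kappa_2^{l_j})\lambda^{2rj}\big)$, which decays exponentially in $j$. Hence $\Xi$ is $C^r$, with arbitrarily small norm when $j_0$ is large. In $Q_2(\rho)$, add $\Xi(v)\beta(4u)\beta(4z)$ to the first component.

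Put $\hat V_{j,i}=\lambda^{1-l_j}V_{j,i}$. Consider a point $p_2+(U,V,Z)$ with $|U|,|Z|\le\rho/2$ and $|V-\hat V_{j,i}|\le\rho\lambda^{-L_j}/100$. It spends $l_j$ iterates near $p_2$, the last of which adds the constant value of $\Xi$. It then shadows the orbit in Lemma 2.1 for $n_j$ iterates. Its $L_j$-th iterate is therefore the entry point
$$p_1+\big(u^*_{j+1}+e_j(U-U_q+w_{j,i}),\ \ v^*_{j+1}+\lambda^{L_j}(V-\hat V_{j,i}),\ \ z\big),\qquad|z|\le\rho/2.\tag{2.3}$$
For $j=j_0-1$, replace $U-U_q+w_{j,i}$ by $U$.

### 2.4. The gate

The last modification takes place in the *gate*, the ball of radius $\delta$ about $q$. Write a point near $q$ as $q+x$, with $x=(u,w,z)$, and write its image as $p_2+(U,V,Z)$. At present $(U-U_q,V)=(\kappa u,\lambda w)$. We do not change $Z$.

The matrices
$$B_t=(1-t)\begin{pmatrix}\kappa&0\\0&\lambda\end{pmatrix}+t\begin{pmatrix}0&-1\\1&1\end{pmatrix},\qquad0\le t\le1,$$
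have positive determinant and lower right entry at least $1$. Choose a smooth function $t(s)\in[0,1]$, equal to $0$ for $s\ge1$ and to $1$ for $s\le1/R$, with $\sup|s\,t'(s)|$ very small. This is possible for a large constant $R$. Set
$$(U-U_q,V)^{\sf T}=B_{t(|x|/\delta)}(u,w)^{\sf T}.$$
The derivative along leaves is uniformly close to the path $B_t$. On each leaf the map is thus a local diffeomorphism that is linear outside a compact set, and hence a diffeomorphism. Moreover $\partial_wV\ge1/2$.

Let $\delta_1=\delta/(2R)$, and let $\delta_2$ be a small fixed multiple of $\delta_1$. In the *box* $|u|,|z|\le\delta_1$, $|w|\le\delta_2$, we now have $U=U_q-w$ and $V=u+w$. There we replace $V$ by
$$V=u+\Psi(w)+F(u,z)\big(w-\Psi(w)\big),\qquad F=1-\beta_1(u/\delta_1)\beta_2(z/\delta_1).\tag{2.4}$$
Here $\beta_1,\beta_2$ are bumps with values in $[0,1]$ and support in $[-1,1]$. Near $0$ we have $\beta_2=1$ and $\beta_1(s)=1-s^2$, and $\beta_1(s)<1$ for all $s\ne0$.

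The function $\Psi$ is the staircase given by the next lemma, which is proved in the Appendix. Put
$$c_{j,i}=\hat V_{j,i}-y_j-\tau_j(v_q+w_{j,i}).$$

**Lemma 2.2.** *There is an increasing $C^r$ function $\Psi$, with $\Psi(w)=w$ for $|w|\ge\delta_2$, such that:*

* **(a)** *$0\le\Psi'\le C$ and $|\Psi''|\le C\delta^{-1}(\Psi')^{1-\epsilon}$ everywhere.*
* **(b)** *$|\Psi|\le C\delta(\Psi')^{1/2}$ outside the windows.*
* **(c)** *$\Psi(w)=c_{j,i}+\tau_j(w-w_{j,i})$ on the step of $I_{j,i}$.*
* **(d)** *On $I_{j,i}$ we have $|\Psi|\le C\lambda^{-l_j}$, $\Psi'\ge\tau_j/C$ and $|\Psi-c_{j,i}|\le C\Psi'$. Within distance $j^{-7}2^{-j}$ of $I_{j,i}$ we have $|\Psi''|\le Cj^62^j\Psi'$.*

Since $\delta_2/\delta_1$ is small, in the box we have
$$\tfrac12\le\partial_uV\le2,\qquad\partial_wV=F+(1-F)\Psi',\qquad F\ge(u/\delta)^2/C.\tag{2.5}$$
The first inequality shows that (2.4) gives a diffeomorphism. This completes the definition of $f$.

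In the gate, the derivative along leaves and its inverse are bounded by $C$, and the second derivatives along leaves are bounded by $C/\delta$. Outside the gate, $f$ multiplies $\dot v$ by exactly $\lambda$.

**Lemma 2.3.** *The map $f$ has a partially hyperbolic splitting in which $E^{cu}$ is the tangent bundle of the leaves.*

*Proof.* The map preserves the leaves and acts on the quotient bundle by $\lambda^{-1-b}$. Fix $\lambda^{-1-b}<\kappa'<\kappa''<\kappa_2$.

Outside the gate, $Df|E^{cu}$ is triangular. Its diagonal is $(\alpha,\lambda)$ with $\kappa''\le\alpha\le\lambda/5$, and its off-diagonal entry is bounded. A product of $t$ such matrices has norm at most $C\lambda^t$, and hence co-norm at least $(\kappa'')^t/C$.

Each visit to the gate costs a bounded factor, and the time between visits tends to infinity as $\delta\to0$. So $\|Df^t|E^{cu}\|_{\rm co}\ge(\kappa')^t/C$. The usual graph-transform series then converges to a continuous invariant complement $E^s$, with $\|Df^t|E^s\|\le C\lambda^{-(1+b)t}$. ∎

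## 3. Captured orbits

In this section we describe the chain of strips and the orbits that follow it. Put
$$d_j=\tfrac1{10}|I_{j+1}|\lambda^{-L_j-K(j+1)}\asymp j^{-2}\tau_j\lambda^{-gj},\qquad T_j=1+L_j+K(j+1),$$
and define the strips
$$R_j=\{q+(u,w,z):\ w\in I_j,\ |u-y_j-\tau_j(v_q+w)|\le d_j,\ |z|\le\lambda^{-Kj}\}.$$

**Lemma 3.1.** *Let $x\in R_j$ have its $w$-coordinate in a step. Then $f^{T_j}(x)\in R_{j+1}$ and*
$$\det(Df^{T_j}|E^{cu}_x)\asymp\lambda^{(g+\sigma)j}.$$
*A vector of positive slope $\tau\asymp\tau_j$ is mapped to one of slope $\tau_{j+1}(1+O(\lambda^{-\sigma j}))$, and*
$$\dot w'/\dot w=\lambda^{L_j+K(j+1)}(\tau+\tau_j)\big(1+O(\lambda^{-\sigma j})\big)\asymp\lambda^{gj}.$$

*Proof.* On $R_j$ we have $F=(u/\delta_1)^2\le\lambda^{-2Kj+j}=o(d_j)$. By Lemma 2.2(c),
$$V-\hat V_{j,i}=\big[u-y_j-\tau_j(v_q+w)\big]+2\tau_j(w-w_{j,i})+O(F).$$
Since $\tau_j2^{-j}=o(d_j)$, this gives $|V-\hat V_{j,i}|\le2d_j$.

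Apply (2.3), and then (2.2) with $k=K(j+1)$. The point $f^{T_j}(x)=q+(u',w',z')$ satisfies
$$w'=w^*_{j+1}+\lambda^{L_j+K(j+1)}(V-\hat V_{j,i}),$$
$$u'=y_{j+1}+\tau_{j+1}(v_q+w')-\kappa^{K(j+1)}e_j(w-w_{j,i}).$$
Thus $|w'-w^*_{j+1}|\le|I_{j+1}|/5$. Also $\kappa^{K(j+1)}e_j\asymp\tau_j\lambda^{\sigma j}$, so the last term in $u'$ is $O(\tau_j\lambda^{-(g+\sigma)j})=o(d_{j+1})$. The bound on $z'$ is immediate, and so the image lies in $R_{j+1}$.

The remaining assertions follow by differentiating these two formulas, using $\partial_uV=1+O(\lambda^{-\sigma j})$ and $\partial_wV=\tau_j(1+O(\lambda^{-\sigma j}))$. ∎

Call a point *captured* if, for some $j_1$, its orbit visits $R_{j_1},R_{j_1+1},\dots$ in succession, at time intervals $T_{j_1},T_{j_1+1},\dots$, always over a step. The captured points form an invariant Borel set. Write $T=(1+a)K+g$, so that $T_j=Tj+O(1)$.

**Lemma 3.2.** *Every captured point is historic and satisfies Theorem 1(1), with*
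$$\chi_1=(g/T)\log\lambda,\qquad\chi_2=(\sigma/T)\log\lambda .$$

*Proof.* A time $t$ between the visits to $R_j$ and $R_{j+1}$ satisfies $t=Tj^2/2+O(j)$, with constants depending on the point. Apply Lemma 3.1 to two independent vectors at the first visit, of slopes $\tau_{j_1}$ and $2\tau_{j_1}$. We get
$$\lg\|Df^t|E^{cu}\|=gj^2/2+O(j),\qquad\lg|\det Df^t|E^{cu}|=(g+\sigma)j^2/2+O(j).$$
The co-norm is the quotient of the determinant by the norm. This gives both limits.

Let $\varphi$ be continuous with values in $[0,1]$, equal to $1$ on $Q_3(2\rho)$ and supported in $Q_3(4\rho)$. Between the visits to $R_j$ and $R_{j+1}$, the sum of $\varphi$ along the orbit is at least $2\nu j$ if $\iota(j)=3$, and at most $\nu j+1$ if $\iota(j)=4$. By the choice of $\iota$, the averages of $\varphi$ have upper limit at least $2\nu/T$ and lower limit at most $\nu/T$. ∎

We now single out curves on which many points are captured. Consider a $C^1$ curve $[-1,1]\to\mathbb T^3$ contained in a leaf, with $\sup|\dot v|\le2\inf|\dot v|$. Its *center* is the image of $0$, and its *size* is $|\dot v(0)|$. The curve is *good* in either of the following cases.

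* **(I)** Its size is $h_0$, and $|\dot u|\le3|\dot v|$.
* **(II)** For some $j\ge j_0$, its size is $4|I_{j,1}|$, its slope is positive and $\asymp\tau_j$, and its center lies in $R_j$ with $|u-y_j-\tau_j(v_q+w)|\le d_j/2$.

**Lemma 3.3.** *There is $c_*>0$ such that, on every good curve, the parameters of captured points have Lebesgue measure at least $c_*$.*

*Proof.* First consider a graph over a step, contained in $R_j$, with positive slope $\asymp\tau_j$. By Lemma 3.1, it is mapped with bounded distortion to a graph in $R_{j+1}$. This graph covers at least $\lambda^{gj}/C$ cells and has slope $\tau_{j+1}(1+O(\lambda^{-\sigma j}))$.

Keep only the complete steps of the new graph. This loses a proportion $O(j^{-2})$. Each step that is kept is mapped to a graph of the same kind at the next level, now with distortion $1+O(\lambda^{-\sigma j})$. These distortions have a bounded product, so the total loss is at most $C\sum_{i\ge j_0}i^{-2}<1/2$. A definite proportion of the original graph is therefore captured.

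A curve of type (II) contains such a graph, because $\tau_j2^{-j}=o(d_j)$. This settles type (II).

Now take a curve of type (I). Outside the gate, $f$ preserves the bound $|\dot u|\le3|\dot v|$ and multiplies vertical lengths by $\lambda$. Since $\delta\ll h_0$, before each iterate we can pass to a subcurve that misses the gate and keeps a third of the vertical length. After a bounded time we obtain vertical length $30\rho$, and hence a piece of vertical length $\rho$ outside $Q_1(3\rho)\cup Q_2(3\rho)$.

The image of this piece has vertical length $\lambda\rho$ and slope at most $3\lambda^{b-1}$. By (D1), it crosses the square $\{v=0,\ |u|,|z|\le\rho/4\}$ at $p_2$. Under further iteration, the part that stays near $p_2$ converges in $C^1$ to the vertical axis, uniformly in the original curve.

By (2.3) at level $j_0-1$ and by (2.2), an iterate maps a piece of this axis onto the graph $u=y_{j_0}+\tau_{j_0}(v_q+w)$, $w\in I_{j_0}$, inside $R_{j_0}$. So in a uniformly bounded time, and without passing through the gate, a subcurve becomes a graph of the kind treated first. ∎

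## 4. A sifting argument for arcs

This section proves that every sufficiently regular curve has good iterates around each of its points.

### 4.1. Arcs and their moves

An *arc* is a $C^2$ curve $\gamma:[-1,1]\to\mathbb T^3$, contained in a leaf, with $\gamma(0)\notin P$ and
$$|\dot u|\le\tfrac12|\dot v|,\qquad|\ddot u|,|\ddot v|\le\tfrac1{10}|\dot v|,\qquad\dot v\ne0 .$$
A *descendant* of $\gamma$ is a curve $s\mapsto f^t\gamma(\theta s)$, with $t\ge0$ and $0<\theta\le1$. Restriction by the factor $\theta$ multiplies both the size and the ratios $\ddot u/\dot v$, $\ddot v/\dot v$ by $\theta$. In particular, an arc of size at least $h_0$ has a good descendant. For an arc of size $h$ we put $\Phi=-\lg h$.

**Lemma 4.1.** *Let $\gamma$ be an arc of size $h<h_0$. If $\gamma(0)\notin Q$, then $f\circ\gamma$ is an arc, with $\Phi'=\Phi-1$.*

*Suppose instead that $\gamma(0)$ is an entry point of depth $k$. If $\lambda^kh\ge h_0$, then $\gamma$ has a good descendant. If $\lambda^kh<h_0$, then $\gamma$ has a later descendant which is an arc, and one of the following holds.*

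**(A)** *$\Phi'\le\Phi-\eta k-1$.*

**(B)** *The exit point is $q+(u,w,z)$ with $w$ in a cell $I_{j,i}$. The slope of $f^k\circ\gamma$ is positive and $\asymp\lambda^{-(1+a)k}$. There are numbers $S$ and $D$ with*
$$S\ge C^{-1}\max\{\tau_j,\lambda^{-(1+a)k}\},\qquad D=u-y_j+O(S)=O(S^{1/2}),\tag{4.1}$$
*such that the new center is the entry point*
$$p_1+\big(u^*_{j+1}+O(e_j2^{-j}),\ v^*_{j+1}+\lambda^{L_j}D,\ z'\big),\qquad|z'|\le\rho/2,\tag{4.2}$$
*and*
$$\Phi'=\max\{\Phi,k+mj\}-G+O(\lg j),\qquad G:=k+L_j+\lg S.\tag{4.3}$$

*Every new arc in this lemma satisfies $|\dot u|\le\frac38|\dot v|$.*

*Proof.* If $\gamma(0)\notin Q$, the arc misses both the tilt and the gate. The $u$- and $v$-derivatives of the first component are at most $\lambda/5$, and its second derivatives are bounded. Since $h_0$ is small, the first assertion follows from the chain rule.

Let $\gamma(0)$ be an entry point. While the curve stays in $Q$ with size at most $h_0$, the chain rule gives
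$$|\dot u|\le3|\dot v|,\qquad|\ddot u|\le|\dot v|,\qquad|\ddot v|\le|\dot v|/10 .$$
If $\lambda^kh\ge h_0$, a suitable restriction therefore reaches a good curve of type (I).

Assume from now on that $\lambda^kh<h_0$. If the exit point is at distance at least $\rho_0$ from $q$, the next iterate acts on the curve by $\operatorname{diag}(\kappa,\lambda)$. The result is an arc of size $\lambda^{k+1}h$, and (A) holds.

It remains to treat exit points $q+x$ with $|x|<\rho_0$. For these the depth $k$ is large.

*Step 1: the slope at the exit.* Along $\gamma$ we have $|v|\le2\rho\lambda^{-k}$. With $B=\beta(4u)\beta(4z)\in[0,1]$, the first iterate has
$$\tilde u_1=\kappa(u+v)+(1-B)(\lambda-\kappa)v .$$
Hence $\kappa/3\le\dot{\tilde u}_1/\dot v\le2\lambda$ and $|\ddot{\tilde u}_1|\le C|\dot v|$. Each later iterate in $Q$ multiplies $\tilde u$ by $\kappa$, and $\tilde u=u$ near $q$. So the slope $\tau=\dot u/\dot w$ at the exit satisfies
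$$0<\tau\asymp\lambda^{-(1+a)k},\qquad|\dot\tau|\le C\tau .$$

*Step 2: crossing the gate.* Put
$$S=\dot V/\dot w=\partial_wV+\tau\,\partial_uV\le C .$$
Outside the box, $S\ge1/4$. Inside it, (2.5) gives $S\ge(F+\Psi'+\tau)/C$. In particular, $S\ge\lambda^{-(1+a)k}/C$ in both cases. Moreover,
$$\dot S=(\partial_w^2V+2\tau\,\partial_u\partial_wV+\tau^2\partial_u^2V)\dot w+\dot\tau\,\partial_uV .$$
Let $\Delta=\max\{\delta,|x|\}$. By Lemma 2.2(a), within distance $\Delta/2$ of the exit point we have
$$|\dot S|\le C\big(S+\Delta^{-1}S^{1-\epsilon}|\dot w|\big).\tag{4.4}$$
Below, $S$ without further qualification denotes the value at the center. We call the passage *steered* if $w$ lies in a window $I_j$ and $S\le\lambda^{-2(1+\epsilon)L_j}$.

*Step 3: passages that are not steered.* We claim that, at the center,
$$|V|\le C\Delta S^{1/2-\epsilon}.\tag{4.5}$$
This is clear outside the box. Inside it, (2.4) and (2.5) give $|V|\le|\Psi|+C\delta S^{1/2}$. Outside the windows, Lemma 2.2(b) finishes the estimate. In $I_j$ we have
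$$|\Psi|\le C\lambda^{-l_j}\le\delta\lambda^{-(1-\epsilon)L_j}\le\delta S^{1/2-\epsilon},$$
because the passage is not steered. This proves the claim.

Restrict the curve so that its size at the exit is
$$h_1=C_1^{-1}\min\{\lambda^kh,\Delta S^\epsilon\},$$
where $C_1$ is a large constant. By (4.4) and continuity, $|\dot S|\le S/100$ along the restricted curve. Consequently $|\ddot V|\le|\dot V|/10$. We also have $|\dot U|+|\ddot U|\le C|\dot w|$, and (4.5) holds along the whole restricted curve with a larger constant.

Let $l$ be the largest integer with $C\lambda^l\Delta S^{1/2-\epsilon}\le\rho/4$. The next $l$ iterates stay near $p_2$ and act by $\operatorname{diag}(\kappa_2,\lambda)$. After them,
$$\frac{|\dot u|+|\ddot u|}{|\dot v|}\le CS^{-1}\lambda^{-(1+a_2)l}\le C\Delta^{1+a_2}S^{(1/2-\epsilon)(1+a_2)-1}\le C\rho_0 .$$
So we have an arc, and its size is $\asymp h_1S^{1/2+\epsilon}/\Delta$. By (2.1), $S^{1/2+2\epsilon}\ge\lambda^{-(1-\eta)k}/C$. The size is therefore at least
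$$C^{-1}\lambda^{\eta k}\min\{h/\rho_0,\lambda^{-k}\}\ge\lambda^{\eta k+1}h,$$
since $\lambda^{-k}>h/h_0$ and $\rho_0,h_0$ are small. This is (A).

*Step 4: steered passages.* Let $w\in I_{j,i}$, and put $D=V-\hat V_{j,i}$. The center lies in the box, and Lemma 2.2(d) gives $S\ge\tau_j/C$ and $D=u-y_j+O(S)$. Furthermore $|u|\le CS^{1/2}$ by (2.5), and $y_j\le C\tau_j^{1/2}$. This proves (4.1).

Restrict the curve so that its size at the exit is
$$h_1=C_1^{-1}\min\{\lambda^kh,\ j^{-7}2^{-j}\}.$$
Use the last bound of Lemma 2.2(d) in the formula for $\dot S$. It again gives $|\dot S|\le S/100$ and $|\ddot V|\le|\dot V|/10$.

Along the restricted curve,
$$|V-\hat V_{j,i}|\le CS^{1/2}=o(\lambda^{-L_j}),\qquad U=U_q-w .$$
Thus (2.3) applies to the whole curve, and it gives (4.2). At that time,
$$\frac{|\dot u|+|\ddot u|}{|\dot v|}\le\frac{Ce_j}{S\lambda^{L_j}}\le C\lambda^{(\sigma-g)j}.$$
So the curve is an arc, of size $h_1S\lambda^{L_j}$. Taking logarithms gives (4.3). ∎

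### 4.2. Existence of a good time

**Theorem 4.2.** *Every arc has a good descendant.*

*Proof.* Suppose that some arc has none. Lemma 4.1 can then be applied forever, and all the arcs it produces have $\Phi>0$. At every entry point we also have $\Phi\ge k$. Call a move that starts at an entry point a *stay*.

For a stay of type (B) and level $j$, (4.1) gives
$$G\ge gj+\max\{k-Kj,\ a(Kj-k)\}-O(1).\tag{4.6}$$
Treating $k\le2Kj$ and $k>2Kj$ separately, we deduce $G\ge gk/(3K)$. Call such a stay *costly* if
$$G\le2mj\qquad\text{and}\qquad\Phi\le k+gj .$$

*Stays that are not costly.* Consider first such a stay of type (B). If $G>2mj$, then (4.3) and $\Phi\ge k$ give
$$\Phi'\le\Phi+mj-G+O(\lg j).$$
If $\Phi>k+gj$, they give
$$\Phi'\le\Phi+2\sigma j-G+O(\lg j).$$
In both cases $\Phi'\le\Phi-G/3$. Together with (A), this shows that every stay which is not costly satisfies
$$\Phi'\le\Phi-\max\{1,\ gk/(9K)\}.\tag{4.7}$$

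*Costly stays.* In the rest of this proof, the constants in terms $O(j)$ are independent of $K$. For a costly stay, (4.3) and (4.6) give
$$\Phi'\le\Phi+3\sigma j,\qquad k,\Phi,\Phi'=Kj+O(j),\qquad\lg S=-(1+a)Kj+O(j).\tag{4.8}$$
The next move is again a stay. By (4.1) and (4.2), its center has $|v|\le\lambda^{-(1-a)Kj/2+O(j)}$. Its depth therefore satisfies
$$k'\ge(1-a)Kj/3.\tag{4.9}$$

*There are never three costly stays in a row.* Suppose that a costly stay of level $j$ is followed by one of level $j'$ and depth $k'$. By (4.8), $Kj'=Kj+O(j)$. In particular $j/2\le j'\le2j$. By (4.2) and (2.2), the second exit point $q+(u',w',z')$ satisfies
$$u'=\kappa^{k'}u^*_{j+1}+\lambda^{-(1+a)k'}(v_q+w')+O(\kappa^{k'}e_j2^{-j}).\tag{4.10}$$

Suppose first that $j'=j+1$ and $k'=Kj'$. Then this exit point lies in $R_{j'}$, and the last term of (4.10) is $o(d_{j'})$. The curve there has positive slope $\asymp\tau_{j'}$. Its size is at least $\lambda^{-gj'}\gg2^{-j'}$, because the stay is costly. A restriction of it is good of type (II), contrary to our assumption.

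In every other case, $\kappa^{k'}u^*_{j+1}$ and $y_{j'}$ are distinct numbers, of the forms $\kappa^n(1+\frac1{j+1})$ and $\kappa^{n'}(1+\frac1{j'})$ with $n,n'$ integers. They differ by at least $y_{j'}/(Cj'^2)$. The other terms in (4.10), and the error $O(S)$ in (4.1), are at most $\lambda^{-(1+a)Kj'+O(j')}$. Hence the second stay has
$$|D|\ge\lambda^{-(K+1)j'} .$$
By (4.2), the third stay has depth at most $(1-a)Kj'+O(j')$. By (4.8), it starts with $\Phi=Kj'+O(j')$. A costly stay has $\Phi\le(1+2/K)k$, so the third stay is not costly.

*Conclusion.* Consider a maximal run of costly stays, and let $j$ be the level of its last member. The run has length at most two, so it raises $\Phi$ by at most $9\sigma j$. By (4.7) and (4.9), the next stay lowers $\Phi$ by at least
$$(1-a)gj/27>37\sigma j .$$
Every other move lowers $\Phi$ by at least $1$. Thus $\Phi\to-\infty$, which contradicts $\Phi>0$. ∎

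## 5. Proofs of Theorems 1 and 2

Let $\mathcal N$ be the set of points that are not captured.

**Lemma 5.1.** *Let $W$ be a $C^2$ curve in a leaf. If $x\in W\setminus P$ and the slope of $W$ at $x$ has absolute value less than $1/2$, then $x$ is not a Lebesgue density point of $\mathcal N\cap W$.*

*Proof.* Parametrize $W$ near $x$ by $v$. Every sufficiently small interval centered at $x$, affinely rescaled, is an arc. By Theorem 4.2 and Lemma 3.3, it contains an interval centered at $x$ in which captured points have proportion at least $c_*/2$. ∎

### 5.1. Proof of Theorem 1

Apply Lemma 5.1 to vertical segments. By Fubini's theorem, $\mathcal N\setminus P$ has zero area in every leaf. A point of $P$ either eventually leaves $P$ or lies in $Q\cap\{v=0\}$. Since $\mathcal N$ is invariant, it has zero area in every leaf, and hence zero volume. Statements (1) and (2) now follow from Lemmas 2.3 and 3.2.

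Suppose that $\mu$ is an SRB measure. By Birkhoff's theorem, $\mu$-almost no point is historic, so $\mu(\mathcal N)=1$. By absolute continuity of the conditional measures, $\mu$-almost every $x$ is a density point of $\mathcal N$ in its unstable manifold $W^u(x)$. These manifolds are $C^2$, by Pesin's theorem [13] and $r\ge3$. They lie in leaves, because $f^{-1}$ expands the transverse distance between leaves.

The case $\dim W^u(x)=2$ is impossible, since $\mathcal N$ has zero area in leaves. So $\dim W^u(x)=1$ almost everywhere, and the two exponents along $E^{cu}$ are distinct.

The measure $\mu$ has no atom at $p_1$. We may therefore take a $\mu$-typical point $x\notin P$ all of whose later entries have finite depth. Choose a vector at $x$, with slope less than $1/2$ in absolute value, outside the slower Oseledets direction. Apply Lemma 4.1 repeatedly to arcs tangent to this vector, restricting them whenever necessary. At infinitely many times $t$, we find $f^t(x)\notin P$, and the iterated vector has slope at most $3/8$ in absolute value.

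The angle between this vector and $T_{f^t(x)}W^u$ tends to zero. So at some such time, $W^u(f^t(x))$ satisfies the hypotheses of Lemma 5.1 at $f^t(x)$. But $f^t(x)$ is a density point of $\mathcal N$ in that curve. This contradiction proves (3). ∎

### 5.2. Proof of Theorem 2

Let $x$ be captured. Outside the gate the $u$-direction is invariant, and its expansion factor bounds the co-norm from above. Between the visits to $R_j$ and $R_{j+1}$, omitting the iterate through the gate, the product of these factors is
$$\kappa^{K(j+1)}e_j\asymp\lambda^{(\sigma-(1+a)K)j}.$$
For fixed $n$, the blocks of $n$ iterates that meet the gate have density zero. The upper limit in Theorem 2 is therefore at most
$$n\,\frac{\sigma-(1+a)K}{T}\log\lambda<0 .$$
Almost every point is captured, so the theorem follows. ∎

## 6. Appendix: construction of the staircase

*Proof of Lemma 2.2.* Let $\chi$ rise from $0$ to $1$ on $[0,1]$, with $\chi'$ a constant multiple of $\exp(-\frac1s-\frac1{1-s})$. Then
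$$\chi\le C\chi'\ \text{on }[0,\tfrac34],\qquad1-\chi\le C\chi'\ \text{on }[\tfrac14,1],\qquad|\chi''|\le C\chi'(1+|\log\chi'|)^2.\tag{6.1}$$

*The windows.* Define $\Psi$ on the steps by (c). Consider the gap $[\alpha,\alpha+\omega]$ between two consecutive steps, one of which has level $j$. Then $\omega\asymp j^{-4}2^{-j}$, and the boundary between the two cells lies in the middle half of the gap. Let $\ell_-$ and $\ell_+$ be the affine functions prescribed on the left and right steps. On the gap, set
$$\Psi=\ell_-+\chi\big((w-\alpha)/\omega\big)J,\qquad J=\ell_+-\ell_- .$$
Treat the right end of $I_{j_0}$ in the same way, using a gap symmetric about $1/j_0$ and $\ell_+(w)=H(1+w)$, where $H=\lambda^{1-l_{j_0}}$.

By Lemma 2.1 and the definition of $c_{j,i}$, on each gap we have
$$\lambda^{-l_j-2j}/C\le J\le C\lambda^{-l_j},\qquad|J'|\le CJ .$$
Moreover,
$$\Psi'=(1-\chi)\ell_-'+\chi\ell_+'+\chi'J/\omega .$$
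So $\Psi'\ge\tau_j/C$. The first two bounds in (6.1) give $|\Psi-c_{j,i}|\le C\Psi'$ on each cell. The third gives $|\chi''|\le Cj^2(\chi'+\tau_j)$. Since $J\le\omega$, it follows that
$$|\Psi''|\le Cj^2\Psi'/\omega\le Cj^62^j\Psi' .$$
This proves (d).

For $n\le r+1$ we have $|\Psi^{(n)}|\le C\lambda^{-l_j}\omega^{-n}$, which decays exponentially in $j$ because $K$ is large. Thus $\Psi$ extends to $w=0$ with all derivatives up to order $r$ equal to zero. Also $\Psi'\le\lambda^{-l_j/2}$, so $j^62^j\le(\Psi')^{-\epsilon}$. This proves (a) on the steps and gaps.

*Outside the windows.* Fix an odd integer $p>\max\{r,1+1/\epsilon\}$. Fix a smooth function $\psi$ with $\psi(s)=s^p$ near $0$, with $\psi'>0$ away from $0$, and with $\psi(s)=s$ for $|s|\ge\delta_2/\delta$. The function $\Psi_0(w)=\delta\psi(w/\delta)$ satisfies (a) and (b). Set $\Psi=\Psi_0$ for $w\le0$ and for $w\ge3/j_0$.

From the end of the last gap to $2/j_0$, set $\Psi=H(1+w)$. On $[1/j_0,2/j_0]$ we then have $\Psi\le2H$ and $\Psi'\ge H/2$. This gives (b) there, since $j_0$ is large.

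On $[2/j_0,3/j_0]$, interpolate from $H(1+w)$ to $\Psi_0$ by means of $\chi$. Put $s_0=1/(j_0\delta)$, and note that $H$ is exponentially small in $j_0$. Then
$$\Psi'\ge C^{-1}\big(H+(\chi+\chi')s_0^{p-1}\big),\qquad\Psi\le2H+C\delta\chi s_0^p,$$
$$|\Psi''|\le C\delta^{-1}(\chi+\chi'+|\chi''|)s_0^{p-2}.$$
Since $|\chi''|\le C(\chi')^{1-\epsilon}$ and $(p-1)(1-\epsilon)\le p-2$, both (a) and (b) follow. ∎
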